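\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\Azero}{A_0}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\charac}{char}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
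\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\proj}{\mathbb P}
\newcommand{\X}{\mathfrak X}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}[1]{$(\mathrm H_{#1})$}

\title{On zero-cycles of rationally connected varieties in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Lange's exactness theorem for the complex of Pavic--Schreieder only needs triviality of zero-cycles over fields of small transcendence degree, rather than a decomposition of the diagonal. Under the weakest of our hypotheses we also determine the whole Chow group of zero-cycles. In particular, a rationally connected variety with a strictly semi-stable model over the maximal unramified extension of a $p$-adic field has $\CH_0=\Z$. This includes the $p$-primary part, which we treat with norm maps on tori and a residue theorem.
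\end{abstract}

\maketitle

\section{Introduction}

Pavic--Schreieder \cite{PS23} obstruct retract rationality by studying cycles on semi-stable degenerations. Let $\X\to\Spec R$ be a strictly semi-stable scheme over a discrete valuation ring with residue field $k$, and let $Y=\bigcup_{i\in I}Y_i$ be its special fibre. To a field extension $L/k$ they attach the complex
\begin{equation}\label{eq:complex}
\bigoplus_{j\in I}\CH_1(Y_{j,L})\overset{\Phi}{\longrightarrow}\bigoplus_{i\in I}\CH_0(Y_{i,L})\xrightarrow{\ \deg\ }\Z\longrightarrow0,
\end{equation}
where the $i$-th component of $\Phi$ is intersection with the Cartier divisor $Y_i$. For $k$ algebraically closed, Lange \cite[Theorem 1.1]{Lan24} proves that \eqref{eq:complex} is exact for all $L$ if the geometric generic fibre has a decomposition of the diagonal. Related complexes are studied by Hotchkiss--Stapleton \cite{HS25}.

A decomposition of the diagonal makes $\CH_0$ trivial over every field. We need much less. Say that a smooth projective $K$-variety $X$ satisfies \HH{n} if
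\[
\deg\colon\CH_0(X_E)\longrightarrow\Z
\]
is an isomorphism for every field $E$ of transcendence degree at most $n$ over an algebraically closed extension of $K$.

\begin{theorem}\label{thm:main}
Let $R$ be a discrete valuation ring with algebraically closed residue field $k$, and let $\X$ be a strictly semi-stable projective $R$-scheme whose generic fibre satisfies \HH{m+1}. Then \eqref{eq:complex} is exact for every extension $L/k$ of transcendence degree at most $m$.
\end{theorem}

Lange's theorem is the case where \HH{n} holds for all $n$. At the other end, recent work on one-cycles \cite{HW26,TX26,Wu26} shows that \HH{1} holds for \emph{every} rationally connected variety in characteristic $0$, see Proposition \ref{prop:RC}. The shift from $m$ to $m+1$ is necessary for $m=0$, see Remark \ref{rem:Enriques}.

The cokernel of $\Phi$ for $L=k$ is a quotient of the Chow group of zero-cycles of the generic fibre when $R$ is henselian. Our second theorem determines this entire group.

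\begin{theorem}\label{thm:CH0}
Let $R$ be an excellent henselian discrete valuation ring with fraction field $K$ and algebraically closed residue field. Let $X$ be a smooth projective $K$-variety which satisfies \HH{1} and has a strictly semi-stable projective model.
\begin{enumerate}[label=(\roman*)]
\item If $\charac K=0$, then $\deg\colon\CH_0(X)\to\Z$ is an isomorphism, whatever the residue characteristic.
\item If $\charac K=p>0$, then $\deg$ is surjective and its kernel is killed by a power of $p$. The kernel vanishes if $X$ has a decomposition of the diagonal over a separable closure of $K$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:main}
Let $K$ be a henselian discretely valued field of characteristic $0$ with algebraically closed residue field $k$, for instance $\Q_p^{\mathrm{nr}}$. Let $X$ be a smooth projective rationally connected $K$-variety with a strictly semi-stable projective model. Then \eqref{eq:complex} is exact for $L=k$, and $\deg\colon\CH_0(X)\to\Z$ is an isomorphism.
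\end{cor}

If $\charac k=0$, the corollary is known, even without a semi-stable model: Tian \cite{Tia20} reduces it by the minimal model program to the integral Hodge conjecture for one-cycles, now proved in \cite{HW26,TX26}. In mixed characteristic it was known for surfaces \cite{CT83} and for smooth models with separably rationally connected special fibre \cite{Kol04}. For geometrically retract rational $X$, Lange \cite[Corollary 6.6]{Lan24} obtains it after inverting $p=\charac k$, using the theorem of Saito--Sato \cite{SS10}; see also \cite{EW16}. Corollary \ref{cor:main} removes both the rationality assumption and the inversion of $p$. To our knowledge it is new already for good reduction, since the special fibre need not be separably rationally connected.

\begin{remark}
We do not remove the semi-stability hypothesis in mixed characteristic. If $X$ acquires a model as above over an extension of degree $e$, the corollary and a norm argument show that the kernel of the degree map on $\CH_0(X)$ is killed by $e$.
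\end{remark}

The proofs rest on one observation. Under \HH{1}, all points of a given curve in $X$ become rationally equivalent over a finite, possibly very ramified, extension. Norms of their differences therefore vanish in $\CH_0(X)$. Applied to a curve through a double point of $Y$, this gives Theorem \ref{thm:main}.

For Theorem \ref{thm:CH0} we filter $\CH_0(X)$ by congruences between sections. Norms are surjective on tori, and this shows that each graded piece is a quotient of a sum of tangent spaces. A residue theorem reduces its vanishing to that of the $1$-forms on $Y$. Zero-cycles are lifted from the special fibre as in \cite{SS10,KEW16}. The link between congruences and differential forms is inspired by \cite{GG05,BN23}.

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:basechange} compares cycles before and after a ramified base change. The filtration is introduced in Section \ref{sec:curves} and its graded pieces are analysed in Section \ref{sec:graded}. The theorems are proved in Section \ref{sec:proofs}.

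\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $\Azero$ for the kernel of the degree map on $\CH_0$. Rational connectedness is meant geometrically. We use intersections with Cartier divisors, localization and specialization over a discrete valuation ring as in \cite[Chapters 2 and 20]{Ful98}.

\subsection{The conditions \HH{n}}
These conditions are stable under field extension and under products with projective spaces. If $X$ satisfies \HH{0}, the argument of Bloch--Srinivas \cite{BS83} gives an integer $N\geq1$ with
\begin{equation}\label{eq:exponent}
N\cdot\Azero(X_E)=0\quad\text{for all fields }E\supset K.
\end{equation}

The next statement is a special case of \cite[Lemma 27]{Wu26}; we recall the argument. It is used only for Corollary \ref{cor:main}.

\begin{proposition}\label{prop:RC}
Smooth projective rationally connected varieties in characteristic $0$ satisfy \HH{1}.
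\end{proposition}

\begin{proof}
We use two results.
\begin{enumerate}[label=(\alph*)]
\item For a smooth projective rationally connected complex variety $W$, one-cycles modulo algebraic equivalence map isomorphically to $H_2(W,\Z)$ (\cite[Theorems 1.1 and 3.2]{HW26}, \cite[Corollary 1.8]{TX26}).
\item Given (a), the homology $H_2(-,\Z/N)$ of a simple normal crossing fibre in a regular projective one-parameter family of rationally connected varieties is generated by curves \cite[Theorem 1.3]{Tia20}.
\end{enumerate}
Descend a given cycle to a curve over a countable algebraically closed field, and embed that field in $\C$. By spreading out and specializing, it suffices to treat $E=\C(B)$ for a complex curve $B$. By taking norms, it suffices to show that any two $E$-points of $X$ are rationally equivalent, for all such $E$. By Weil restriction along a finite map $B\to\proj^1$, it suffices to show this for two points of a rationally connected variety $V$ over $\C(t)$.

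Take a smooth projective model $W\to\proj^1$ of $V$ with simple normal crossing fibres. It is rationally connected by \cite{GHS03}. Let $N$ be as in \eqref{eq:exponent} for $V$. As the smooth fibres are simply connected, the difference of the two sections is homologous modulo $N$ to a class supported on finitely many fibres, hence to a vertical cycle by (b). Algebraically trivial cycles form a divisible group. So (a) shows that the difference of the two points lies in $N\cdot\Azero(V)=0$.
\end{proof}

\subsection{Strictly semi-stable families}\label{sec:sss}
A flat projective $R$-scheme $\X$ is \emph{strictly semi-stable} if it is regular and its special fibre $Y$ is a geometrically reduced simple normal crossing divisor. We put $Y_{ij}=Y_i\cap Y_j$, write $Y^\circ$ for the smooth locus of $Y$, and set $Y_i^\circ=Y_i\cap Y^\circ$. Every section of $\X$ reduces to a point of $Y^\circ$.

The complex \eqref{eq:complex} depends only on $Y_L$ \cite[Lemma 3.2]{PS23}, so it is unchanged by completing $R$. If $k$ is algebraically closed, the base change of $\X$ along a finite extension of discrete valuation rings becomes strictly semi-stable after blow-ups with centres in the special fibre \cite[Proposition 2.2]{Har01}.

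\subsection{The general setup}

\begin{setup}\label{setup}
The ring $R$ is a complete discrete valuation ring with uniformizer $\pi$, valuation $\mathrm v$, fraction field $K$ and algebraically closed residue field $k$. The scheme $\X$ is strictly semi-stable and projective over $R$, with geometrically connected generic fibre $X$ of dimension $d$. We fix $x_0\in X(K)=\X(R)$, which exists by Hensel's lemma.

For a finite extension $K'/K$ we write $e$ for its degree, $R'$ for its valuation ring and $\pi'$ for a uniformizer. The minimal polynomial of $\pi'$ is Eisenstein of degree $e$. Since $K$ is a $C_1$-field \cite{Lan52}, the norm $\Nm\colon K'^*\to K^*$ is surjective.
\end{setup}

\begin{lemma}\label{lem:curve}
Assume that $X$ satisfies \HH{m+1}. Let $F/K$ have transcendence degree at most $m$, suppose that $F\otimes_K\overline K$ is a field, and let $C\subset X_F$ be a curve. There is a finite extension $K'/K$ such that $[P]=[x_0]$ in $\CH_0(X_{F''})$ for every field $F''\supset F\otimes_KK'$ and every smooth $F''$-point $P$ of $C$.
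\end{lemma}

\begin{proof}
Let $\eta$ be a generic point of the smooth locus of $C$ over $F\otimes_K\overline K$. Its residue field has transcendence degree at most $m+1$ over $\overline K$, so $[\eta]=[x_0]$ in $\CH_0(X_{\kappa(\eta)})$. The finitely many components and these rational equivalences are defined over $F\otimes_KK'$ for some finite $K'/K$. Now extend scalars to $F''$ and specialize at $P$.
\end{proof}

We say that $K'$ \emph{trivializes} $C$. Every finite extension of $K'$ then does so too.

\section{Analysis of the ramified base change}\label{sec:basechange}

We work in Setup \ref{setup}. Let $L/k$ be finitely generated of transcendence degree $r\leq m$. It is a finite separable extension of $k(T_1,\dots,T_r)$. Let $A$ be the corresponding finite \'etale extension of the henselization of $R[T_1,\dots,T_r]_{(\pi)}$. Its fraction field $F$ has transcendence degree $r$ over $K$.

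For $K'/K$ finite, $A'=A\otimes_RR'$ is given by an Eisenstein equation over $A$. It is therefore a henselian discrete valuation ring with residue field $L$ and fraction field $F'=F\otimes_KK'$.

For $\alpha\in\CH_0(Y_{ij,L})$, let $\delta_{ij}(\alpha)\in\bigoplus_l\CH_0(Y_{l,L})$ have the entries $\alpha$ at $i$, $-\alpha$ at $j$, and $0$ elsewhere. The quotient of $\bigoplus_l\CH_0(Y_{l,L})$ by all these classes is $\CH_0(Y_L)$.

\begin{proposition}\label{prop:special}
If $X$ satisfies \HH{m}, then $\Azero(Y_L)=0$.
\end{proposition}

\begin{proof}
By the moving lemma on the smooth varieties $Y_{i,L}$, a class $\beta\in\Azero(Y_L)$ is represented by a cycle on $Y^\circ_L$. Lifting a regular system of parameters at each of its points gives finite flat subschemes of $\X_A$, as $A$ is henselian. We obtain $\widetilde\beta\in\Azero(X_F)$ such that $\widetilde\beta_{F'}$ specializes to $\beta$ for every $K'$. By \HH{m}, we have $\widetilde\beta_{F'}=0$ for $K'$ large.
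\end{proof}

The following map plays the role of the formula \cite[Proposition 5.9]{Lan24}. Its definition needs no resolution of $\X_{A'}$.

\begin{construction}\label{const:rho}
The pull-back of $Y_i$ to $\X_{A'}$ is a Cartier divisor with support $Y_{i,L}$. Intersecting with these divisors gives a homomorphism $\CH_1(\X_{A'})\to\bigoplus_i\CH_0(Y_{i,L})$. On cycles of $Y_L$ it equals $\Phi$, because it involves only the line bundles $\OO(Y_i)|_{Y_L}$ and their canonical sections. By the localization sequence it induces
\[
\rho\colon\CH_0(X_{F'})\longrightarrow\operatorname{coker}\Phi .
\]
For an $A'$-point $P$ with reduction $y$, the $i$-th entry of $\rho(P)$ is $[y]$ times the $\pi'$-adic valuation at $P$ of a local equation of $Y_i$.
\end{construction}

\begin{proposition}\label{prop:double}
If $X$ satisfies \HH{m+1}, then every $\delta_{ij}(\alpha)$ lies in the image of $\Phi$.
\end{proposition}

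\begin{proof}
By the moving lemma on $Y_{ij,L}$ we may assume that $\alpha$ is a closed point $y$ on no third component. The map $\Phi$ commutes with push-forward along finite extensions of $L$, so we may also assume that $y$ is $L$-rational.

Choose regular parameters $z,w,t_1,\dots,t_{d-1}$ of $\X_A$ at $y$ with $zw=\pi$, where $z$ defines $Y_i$ and $w$ defines $Y_j$. They give a map to $\Spec A[z,w,t_1,\dots,t_{d-1}]/(zw-\pi)$ which is \'etale at $y$. Let $C\subset X_F$ be the curve defined near $y$ by $t_1=\dots=t_{d-1}=0$. Let $K'$ trivialize $C$, with $e\geq3$.

For $s=1,2$, Hensel's lemma gives an $A'$-point $P_s$ with reduction $y$ and coordinates $(\pi'^s,\pi/\pi'^s,0,\dots,0)$. It is a smooth point of $C$, so $[P_1]=[P_2]$ in $\CH_0(X_{F'})$. The entries of $\rho(P_s)$ at $i$ and $j$ are $s[y]$ and $(e-s)[y]$. Hence $\delta_{ij}(y)=\rho(P_2)-\rho(P_1)=0$ in $\operatorname{coker}\Phi$.
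\end{proof}

\section{Curves and congruences}\label{sec:curves}

In this section and the next we work in Setup \ref{setup} and assume that $d\geq2$ and that $X$ satisfies \HH{1}. We fix a very ample line bundle $\OO(1)$ on $\X$.

\begin{definition}
For $n\geq1$, let $\Fil^n\subset\Azero(X)$ be generated by the classes $[x]-[x']$, where $x,x'\in\X(R)$ agree modulo $\pi^n$.
\end{definition}

\begin{definition}
Let $s_1,\dots,s_{d-1}$ be sections of positive powers of $\OO(1)$, and let $Z=V(s_1,\dots,s_{d-1})$. We call $Z$ \emph{admissible} if $Z_k$ is a reduced curve; then $Z$ is flat over $R$. We call $Z$ \emph{transversal of degree $n$} if all $s_l$ have degree $n$ and they cut every intersection of components of $Y$ transversally. We write $Z_{(n)}=Z\otimes_RR/\pi^n$.
\end{definition}

A transversal curve is regular. Its special fibre is a connected nodal curve with smooth components $C_i=Z\cap Y_i$, and it has a node on every non-empty $Y_{ij}$.

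We use Serre vanishing and Bertini's theorem in the usual way. In large degree, sections lift from a given closed subscheme to $\X$. They can be required to vanish on a given finite flat subscheme, or to have given jets at finitely many points, while being general elsewhere. In particular there are transversal curves through any two sections. There are also transversal curves through finitely many points of $Y$ that lie on at most two components, with given tangent directions not tangent to the double locus.

\subsection{Classes of line bundles}
For a line bundle $M$ on an admissible curve $Z$, let $\cl(M)\in\CH_0(X)$ be the push-forward of $c_1(M_K)\cap[Z_K]$.

\begin{lemma}\label{lem:cl}
The map $\cl$ induces a homomorphism $\Pic(Z_{(n)})\to\CH_0(X)/\Fil^n$ which depends only on the subscheme $Z_{(n)}\subset\X$.
\end{lemma}

\begin{proof}
A sufficiently ample line bundle on $Z_{(n)}$ has a section whose zeros on $Z_k$ are simple and lie in the smooth locus. So every line bundle on $Z_{(n)}$ is of the form $\OO(\sum n_j\bar x_j)$ for $R/\pi^n$-points $\bar x_j$ of the smooth locus. These points lift to $Z$, hence $\Pic Z\to\Pic Z_{(n)}$ is surjective.

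Suppose that $M$ is trivial on $Z_{(n)}$. Take a very ample $H$ on $Z$ with $H^1(Z_k,H)=0$, and a section of $H$ with simple zeros in the smooth locus of $Z_k$. Its restriction to $Z_{(n)}$ also lifts to a section of $H\otimes M$. The two zero schemes are unions of sections which agree modulo $\pi^n$. Thus $\cl(M)\in\Fil^n$.

The induced map sends $\OO(\sum n_j\bar x_j)$ to $\sum n_j[x_j]$, for arbitrary lifts $x_j\in\X(R)$. This description involves only $Z_{(n)}$.
\end{proof}

\begin{construction}\label{const:local}
Let $y\in Z_k$ be a closed point, and let $\eta_1,\dots,\eta_r$ be the generic points of the components of $Z_k$ through $y$. A tuple $\varphi=(\varphi_1,\dots,\varphi_r)$ of units $\varphi_a\in\OO_{Z_{(n)},\eta_a}$ is a unit of the total quotient ring of $\OO_{Z_{(n)},y}$. It defines a Cartier divisor supported at $y$, which can also be read off in the completed local ring. We denote its class by
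\[
\langle\varphi\rangle_y\in\CH_0(X)/\Fil^n .
\]
This class is additive in $\varphi$ and vanishes for units of $\OO_{Z_{(n)},y}$. If $\varphi$ is given at all generic points of $Z_k$, then $\sum_y\langle\varphi\rangle_y=0$.

Suppose that $\varphi$ lifts to a unit $\widetilde\varphi$ of the semi-local ring of $Z$ at $\eta_1,\dots,\eta_r$. Write $\widetilde\varphi=u_1/u_2$ with $u_1,u_2\in\OO_{Z,y}$ non-zero at each $\eta_a$. As $R$ is henselian, the $V(u_l)\subset\Spec\OO_{Z,y}$ are finite over $R$, so they are Cartier divisors on $Z$. Hence $\langle\varphi\rangle_y$ is the class of the part of the cycle $\operatorname{div}(\widetilde\varphi)$ on $Z_K$ that specializes to $y$.
\end{construction}

\begin{lemma}\label{lem:norm}
Let $Z$ be admissible, and let $K'$ trivialize $Z_K$.
\begin{enumerate}[label=(\alph*)]
\item If $M'$ is a line bundle of degree $0$ on $Z_{R'}$, then $\cl(\Nm M')=0$.
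\item If $\varphi$ is a tuple of constants in $R^*$, then $\langle\varphi\rangle_y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $M'_{K'}$ by a divisor on the smooth locus. By Lemma \ref{lem:curve} its class in $\CH_0(X_{K'})$ vanishes, and $\cl(\Nm M')$ is the push-forward of that class. This proves (a).

For (b), write $\varphi=\Nm\varphi'$ for a tuple $\varphi'$ of constants in $R'^*$. The divisor of $\varphi'$ at $y$ has degree $0$. Its line bundle lifts to $Z_{R'}$, and we apply (a).
\end{proof}

\subsection{The two ends of the filtration}

\begin{proposition}\label{prop:first}
For all $x,x'\in X(K)$ we have $[x]-[x']\in\Fil^1$.
\end{proposition}

\begin{proof}
Take a transversal curve $Z$ through $x$ and $x'$, and let $K'$ trivialize it, with $e\geq3$. At a node of $Z_k$ on $C_i\cap C_j$, form the $K'$-points $P_1,P_2$ of $Z$ as in the proof of Proposition \ref{prop:double}. The push-forward of $P_2-P_1$ has class $0$ in $\CH_0(X)$. Its closure has degree $1$ on $C_i$, degree $-1$ on $C_j$, and degree $0$ on the other components.

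As $Z_k$ is connected, it follows that $[x]-[x']=\cl(M)$ for a line bundle $M$ of degree $0$ on every component. The group $\Pic^0(Z_k)$ is semi-abelian, hence divisible. So $M\cong M_1^{\otimes e}=\Nm(M_1\otimes_RR')$ on $Z_k$ for some $M_1$ of degree $0$ on $Z$. Lemmas \ref{lem:cl} and \ref{lem:norm}(a) give the claim.
\end{proof}

\begin{lemma}\label{lem:deep}
\begin{enumerate}[label=(\alph*)]
\item If the integer $N$ is non-zero in $K$ and $n>2\mathrm v(N)$, then $\Fil^n\subset N\cdot\Azero(X)$.
\item If $K'/K$ is finite separable, then $\Fil^n\subset\Nm\Azero(X_{K'})$ for $n$ large.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,x'$ agree modulo $\pi^n$, and take a transversal curve $Z$ through both. On the $\pi$-adic completion $\widehat Z$, the line bundle $\OO(x-x')$ comes from $H^1(\widehat Z,1+\pi^n\OO)$.

For (a) put $a=n-\mathrm v(N)$, so that $2a>n$. Then $(1+\pi^au)^N\equiv1+N\pi^au$ modulo $\pi^{2a}$. By successive approximation, every local section of $1+\pi^n\OO$ is the $N$-th power of a section of $1+\pi\OO$.

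For (b) choose $b\in R'$ with trace $\pi^c$, assume $n>2c$, and put $a=n-c$. Then $\Nm(1+b\pi^au)\equiv1+\pi^nu$ modulo $\pi^{2a}$. So every local section of $1+\pi^n\OO$ is the norm of a section of $1+\pi(\OO\otimes_RR')$.

A surjection of abelian sheaves on the one-dimensional space $Z_k$ is surjective on $H^1$. By Grothendieck's existence theorem, $\OO(x-x')$ is therefore an $N$-th power, respectively a norm, of a line bundle of degree $0$.
\end{proof}

\section{Analysis of the graded pieces}\label{sec:graded}

We keep the assumptions of Section \ref{sec:curves} and suppose that $\charac k=p>0$. We fix $m\geq1$ and aim to show that $\gr=\Fil^m/\Fil^{m+1}$ vanishes. All classes $\langle\varphi\rangle_y$ are formed modulo $\pi^{m+1}$.

\subsection{Tangent vectors}
Let $x\in\X(R)$ have reduction $y$. The lifts of $x\bmod\pi^m$ to $R/\pi^{m+1}$ form a torsor under $T_yY$. For $v\in T_yY$ we thus have a section $x+\pi^mv$, well defined modulo $\pi^{m+1}$, and a class
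\[
\theta_x(v)=[x+\pi^mv]-[x]\in\gr .
\]

\begin{lemma}\label{lem:second}
The class $\theta_x(v)$ depends only on $y$ and $v$, and it is additive in $v$.
\end{lemma}

\begin{proof}
Additivity follows from the first assertion, since $\theta_x(v+v')=\theta_x(v)+\theta_{x+\pi^mv}(v')$.

Let $x'\neq x$ reduce to $y$, and let $u\in T_yY$ be the leading term of $x'-x$. We may assume that $u$ and $v$ are linearly independent. Otherwise, compare both $x$ and $x'$ with $x+\pi u'$ for some $u'$ independent of $v\neq0$.

Choose sections $\ell,s_1,\dots,s_d$ of the same large degree as follows. The section $\ell$ does not vanish at $y$, all $s_l$ vanish on $x$, and $s_2,\dots,s_d$ vanish on $x'$. The differentials of the $s_l/\ell$ at $y$ are dual to a basis starting with $u,v$. Otherwise the sections are general. The $s_l/\ell$ are \'etale coordinates at $y$. We call the first two $z,w$, and write $(z,w)$ for the point near $y$ whose other coordinates vanish. Then $x=(0,0)$ and $x'=(a,0)$ with $0\neq a\in\pi R$.

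Put $b=\pi^m$ and $c=ab$. For $\alpha\in\overline K$ with $0<\mathrm v(\alpha)<\mathrm v(c)$, set
\[
S(\alpha)=[(\alpha,c/\alpha)]-[(\alpha,0)]-[(0,c/\alpha)]+[(0,0)].
\]
Then $S(a)$ represents $\theta_{x'}(v)-\theta_x(v)$, so we must show that $S(a)\in\Fil^{m+1}$.

The curves
\[
Z=V(s_1s_2-c\ell^2,s_3,\dots,s_d),\qquad Z^0=V(s_1s_2,s_3,\dots,s_d)
\]
are admissible and agree modulo $\pi^{m+1}$. Let $K'$ trivialize $Z$ and the two curves $V(s_1,s_3,\dots,s_d)$ and $V(s_2,s_3,\dots,s_d)$. Choose $\alpha\in K'$ with $\Nm(-\alpha)=-a$, and put $\beta=c/\alpha$. Then $0<\mathrm v(\alpha)<\mathrm v(c)$, and $S(\alpha)=0$ in $\CH_0(X_{K'})$.

Let $f$ and $g$ be the characteristic polynomials of $\alpha$ and $\beta$ over $K$. On $Z$ we have $zw=c$, hence $z-\alpha=-\alpha(1-\beta/w)$ and $z-a=-a(1-b/w)$. Our choice of $\alpha$ gives the identity
\[
\frac{f(z)}{z-a}=\frac{g(w)}{w^{e-1}(w-b)}\qquad\text{on }Z.
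\]
The left side is a unit at the generic point of the branch $w=0$ of $Z_k$, and the right side is a unit at that of the branch $z=0$. Let $\varphi$ be this pair of units modulo $\pi^{m+1}$. We compute $\langle\varphi\rangle_y$ twice by Construction \ref{const:local}. On $Z$ we obtain
\[
\Nm[(\alpha,\beta)]-[(a,b)].
\]
On $Z^0$ we use the two expressions on the two components and obtain
\[
\Nm[(\alpha,0)]-[(a,0)]+\Nm[(0,\beta)]-[(0,b)]-(e-1)[(0,0)].
\]
By Lemma \ref{lem:cl} the difference lies in $\Fil^{m+1}$. This difference is $\Nm S(\alpha)-S(a)=-S(a)$.
\end{proof}

We obtain a surjective homomorphism
\[
\theta\colon\mathcal T:=\bigoplus_{y\in Y^\circ(k)}T_yY\longrightarrow\gr .
\]

\subsection{A residue theorem}
Let $C\subset Y_i$ be a smooth curve. A rational section $\sigma$ of $T_{Y_i}|_C\otimes\Omega^1_C$ with only simple poles, all in $Y_i^\circ$, has a total residue $\Res\sigma=\sum_y\Res_y\sigma\in\mathcal T$. We regard functions on $C$ as such sections through $\OO_C=T_C\otimes\Omega^1_C$. Thus $\Res_y(\kappa/z)=\kappa\,\partial_z$ for a local coordinate $z$.

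\begin{lemma}\label{lem:tangential}
Let $Z$ be admissible, and let $g$ be a rational function on $Z_k$.
\begin{enumerate}[label=(\alph*)]
\item The class $\langle1+\pi^mg\rangle_y$ depends only on $Z_k$, $y$ and $g$. It equals $-\theta(\Res_yg)$ if $y$ is a smooth point and a simple pole.
\item If $Z$ is transversal and $g|_{C_i}$ has only simple poles, all in $Y_i^\circ$, then $\theta(\Res g|_{C_i})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (a) holds because $(z+\pi^m\kappa)/z$ has its zero at $z=-\pi^m\kappa$ and its pole at $z=0$. In general, the line bundle of $1+\pi^mg$ at $y$ is the image of the principal part of $g$ under $H^1(Z_k,\OO)\to\Pic Z_{(m+1)}$. By Serre duality, $H^1(Z_k,\OO)$ is spanned by simple principal parts at smooth points. So (a) follows from Lemma \ref{lem:second}.

For (b), let $\varphi$ be $1+\pi^mg$ on $C_i$ and $1$ on the other components. At a node $y\in C_i$, the pair $(g-g(y),0)$ is a regular function on $Z_k$. Hence $\varphi$ is a pair of constants times a unit at $y$, and $\langle\varphi\rangle_y=0$ by Lemma \ref{lem:norm}(b). Now use $\sum_y\langle\varphi\rangle_y=0$ and (a).
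\end{proof}

\begin{construction}\label{const:sigma}
Let $V(s_1,\dots,s_{d-1})$ be transversal of degree $n$, let $C$ be its component in $Y_i$, and put $S=V(s_2,\dots,s_{d-1})$. Let $\nu$ be a rational section of $\OO_C(n)$. Let $h$ be a rational function on $\X$ which is a unit at the generic point of $C$ and has $dh|_C\neq0$.

There is a unique rational section $\sigma=\sigma(h,\nu)$ of $T_{S\cap Y_i}|_C\otimes\Omega_C^1$ with $dh(\sigma)=0$ and $ds_1(\sigma)=\nu\dlog h|_C$. After trivializing $\OO(n)$, in local coordinates $z$ and $w=s_1$ on $S\cap Y_i$, it is
\begin{equation}\label{eq:sigma}
\sigma=\nu\cdot\bigl(\partial_z\log h\cdot\partial_w-\partial_w\log h\cdot\partial_z\bigr)\otimes dz .
\end{equation}

Suppose that $h=H_+/H_-$, that $q\in C\cap Y^\circ$ is a simple zero of exactly one of $H_\pm|_C$, and that $\nu$ is regular at $q$. Then $\Res_q\sigma=\pm v_q$, where $v_q$ is tangent to $S\cap V(H_\pm)$ and satisfies $ds_1(v_q)=\nu(q)$. If the equation $s_1=0$ is changed near $q$ to $s_1=\pi^m\nu$, for a lift of $\nu$, then the section of the curve cut out by $H_\pm$ moves by $\pi^mv_q$.
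\end{construction}

We write $D_i=Y_i\cap\bigcup_{j\neq i}Y_j$.

\begin{lemma}\label{lem:residue}
Let $C\subset Y_i$ be a component of a transversal curve. Let $\sigma$ be a rational section of $T_{Y_i}|_C\otimes\Omega_C^1$ with only simple poles, which vanishes to order at least $m+1$ at $C\cap D_i$. Then $\theta(\Res\sigma)=0$.
\end{lemma}

\begin{proof}
We use the notation of Construction \ref{const:sigma}. The differentials $ds_l$ identify the normal bundle of $C$ with $\OO_C(n)^{d-1}$. Put $\xi=ds_1(\sigma)$. It suffices to find $\sigma_1$ with only simple poles, all in $Y_i^\circ$, with normal components $(\xi,0,\dots,0)$, and with $\theta(\Res\sigma_1)=0$. Indeed, after doing the same for each $s_l$, the remainder is tangent to $C$ and Lemma \ref{lem:tangential}(b) applies.

\emph{Step 1: decomposing $\xi$.} Consider functions $h=H_+/H_-$, with $H_\pm$ of the same large degree, such that:
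\begin{itemize}
\item $H_+-H_-$ vanishes on the divisor $(m+1)\sum_{j\neq i}Y_j$;
\item $H_+H_-$ has only simple zeros on $C$, away from $D_i$ and from the poles of $\xi$.
\end{itemize}
At a given point of $C\setminus D_i$ we can arrange that $\dlog h|_C$ generates $\Omega_C^1$. At a point of $C\cap D_i$ we can arrange that $h-1$ vanishes on $C$ to order $m+1$ or $m+2$, whichever is prime to $p$. So for some finite set of such $h$, the forms $\dlog h|_C$ generate a sheaf containing $\Omega_C^1(-(m+1)D_i)$.

Let $s'$ be a general section of large degree $n'$ vanishing at the poles of $\xi$. Its zeros on $C$ are simple and avoid $D_i$ and the zeros of all $H_\pm$. By Serre vanishing,
\[
\xi=\sum_h\frac{G_h}{s'}\dlog h|_C\qquad\text{with }G_h\in H^0(\X,\OO(n+n')).
\]
We take $\sigma_1=\sum_h\sigma(h,G_h/s')$. By \eqref{eq:sigma}, each summand has only simple poles, at zeros of $s'$ and of $H_\pm$. It remains to treat one summand $\sigma_0=\sigma(h,G/s')$.

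\emph{Step 2: two curves.} The curves
\[
Z=V(s_1s',s_2,\dots,s_{d-1}),\qquad Z'=V(s_1s'-\pi^mG,s_2,\dots,s_{d-1})
\]
are admissible and have the same special fibre. On each of them let $\varphi$ be $h$ at the generic point of $C$, and $1$ at the other generic points. We subtract the relation $\sum_y\langle\varphi\rangle_y=0$ on $Z$ from the same relation on $Z'$. Only three kinds of points can contribute.

At a point $y\in C\cap Y_j$ with $j\neq i$, we have $h\equiv1$ modulo $\pi^{m+1}$ at the generic point of the branch in $Y_j$. So $\varphi$ is the unit $h$ at $y$, and there is no contribution.

At a zero $q$ of $H_\pm$ on $C$, the contribution is $\theta(\Res_q\sigma_0)$ by Construction \ref{const:sigma}.

Finally, let $y$ be a zero of $s'$ on $C$. On $Z$ the pair $\varphi=(h,1)$ lifts to a pair of units on the two components through $y$, so its class is $0$. To compute on $Z'$, trivialize $\OO(1)$ and use the coordinates $z=s'$ and $w=s_1$ on $S$. The curve $Z'$ is given by $zw=\pi^mG$, and $C$ is the branch $w=0$ of its special fibre. In $R[[z,w]]$ write
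\[
h=u\,h_1(z)\,h_2(w)\,(1+zwr),\qquad u\in R^*,\quad h_1=1+\kappa_1z+\cdots,\quad h_2=1+\kappa_2w+\cdots.
\]
Divide $\varphi$ by the constants $(u,1)$, using Lemma \ref{lem:norm}(b), and by the unit $h_1(z)$. This leaves $(h_2(w)(1+zwr),\,h_1(z)^{-1})$. Substitute $w=\pi^mG/z$ on the first branch and $z=\pi^mG/w$ on the second. Modulo $\pi^{m+1}$ we obtain $(1+\pi^mg_1,1+\pi^mg_2)$, where
\[
g_1=\kappa_2G(y)/z+\text{regular},\qquad g_2=-\kappa_1G(y)/w+\text{regular}.
\]
By Lemma \ref{lem:tangential}(a) we may compute the class of this pair on $Z$ instead. There it is the sum of the classes on the two components, which are smooth at $y$. The result is
\[
\theta\bigl(G(y)(\kappa_1\partial_w-\kappa_2\partial_z)\bigr)=\theta(\Res_y\sigma_0),
\]
by \eqref{eq:sigma}. Adding all contributions gives $\theta(\Res\sigma_0)=0$.
\end{proof}

\subsection{Differential forms}
Let $V=\bigoplus_iH^0(Y_i,\Omega^1_{Y_i})$. A tangent vector $v$ to $Y_i$ defines a linear form $\ev^i_v\in V^\vee$. This gives a surjective $k$-linear map $\ev\colon\mathcal T\to V^\vee$.

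\begin{proposition}\label{prop:forms}
The map $\theta$ factors as $\bar\theta\circ\ev$ for a homomorphism $\bar\theta\colon V^\vee\to\gr$.
\end{proposition}

\begin{proof}
The residues in Lemmas \ref{lem:tangential}(b) and \ref{lem:residue} are stable under multiplication by $k$. So they generate a $k$-subspace $\mathcal T_0\subset\ker\theta$. It suffices to show that every $k$-linear form $\lambda$ on $\mathcal T/\mathcal T_0$ is given by an element of $V$, for then $\ker(\ev)\subset\mathcal T_0$.

Fix $i$ and put $\mathcal E=\Omega^1_{Y_i}((m+1)D_i)$. Let $C\subset Y_i$ be a component of a transversal curve. For a finite set $\Sigma\subset C\setminus D_i$, Serre duality gives an exact sequence
\[
H^0\bigl(C,\mathcal E^\vee\otimes\Omega_C^1(\Sigma)\bigr)\xrightarrow{\Res}\bigoplus_{y\in\Sigma}T_yY\longrightarrow H^0(C,\mathcal E|_C)^\vee .
\]
So $\lambda$ agrees on $\Sigma$ with a section of $\mathcal E|_C$, which is unique for $\Sigma$ large. Hence a single section of $\mathcal E|_C$ gives $\lambda$ on $T_yY$ for all $y\in C\setminus D_i$.

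If the degree of the transversal curve is large, this section extends to $Y_i$. This follows from the Koszul complex, because $H^q(Y_i,\mathcal E(-n))=0$ for $q<d$ and $n\gg0$. Choose a finite subset of $Y_i^\circ$ on which no non-zero section of $\mathcal E$ vanishes, and use only curves through this subset. The extension $\lambda_i\in H^0(Y_i,\mathcal E)$ is then independent of $C$. Such curves pass through every point of $Y_i^\circ$, so $\lambda_i$ gives $\lambda$ on all of $Y_i^\circ$.

Suppose that $\lambda_i$ has a pole along $D_i$. Choose $C$ through a general point $y$ of a polar component, in a general direction. Then the $1$-form $\lambda_i|_C$ has a pole at $y$. By Riemann--Roch there is $g\in k(C)$ with only simple poles, all in $Y_i^\circ$, such that $g\lambda_i|_C$ has non-zero residue at $y$ and is regular at the other points of $C\cap D_i$. The residue theorem on $C$ then contradicts $\lambda(\Res g)=0$. So $\lambda_i$ is regular.
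\end{proof}

\begin{lemma}\label{lem:match}
Let $y\in Y_{ij}(k)$ lie on no third component, and let $\tau\in T_yY_{ij}$. Then $\bar\theta(\ev^i_\tau-\ev^j_\tau)=0$.
\end{lemma}

\begin{proof}
Take a transversal curve $Z=V(s_1,\dots,s_{d-1})$ of degree $n$ through $y$. After a linear change of the $s_l$ we have $ds_l(\tau)=0$ for $l\geq2$. Choose $G\in H^0(\X,\OO(n))$ with $G(y)=ds_1(\tau)$, and put $Z'=V(s_1-\pi^mG,s_2,\dots,s_{d-1})$. Let $K'$ trivialize $Z$ and $Z'$, with $p\mid e$, and let $f$ be the minimal polynomial of $\pi'$.

Near $y$ write $\pi=zw$, where $w$ defines $Y_i$ and $z$ defines $Y_j$. As $f$ is Eisenstein, $\psi=f(z)/z$ lies in $\OO_{\X,y}$. It restricts to $z^{e-1}$ on $Y_i$ and to a non-zero constant times $w$ on $Y_j$. Near $y$, it cuts out on $Z_K$ and $Z'_K$ closed points $P$ and $P'$ with residue field $K'$. Both have class $e[x_0]$.

Put $\mathcal Z=V(s_1(s_1-\pi^mG),s_2,\dots,s_{d-1})$. The subscheme $\Delta=V(\psi)\subset\Spec\OO_{\mathcal Z,y}$ is finite and flat over $R$. Let $H_+$ be a general section of large degree vanishing on $\Delta$, let $H_-$ be general of the same degree, and put $h=H_+/H_-$. On $\mathcal Z$, the function $h$ is a unit times $\psi$ at $y$. The other zeros $q$ of $H_+H_-$ on $Z_k$ are simple and lie in $Y^\circ$.

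On each component $C_l$ form $\sigma_l=\sigma(h,G)$. Compare the principal divisors of $h$ on $Z_K$ and on $Z'_K$. Since $[P]=[P']$, Construction \ref{const:sigma} gives
\[
\theta(t)=0,\qquad\text{where }t=\sum_l\sum_{q\in C_l}\Res_q\sigma_l\in\mathcal T .
\]
Apart from the points $q$, the only pole of any $\sigma_l$ is at $y$, for $l=i,j$. On the surface $S\cap Y_i$ we have $h\equiv\text{unit}\cdot z^{e-1}$ modulo $s_1^2$. So \eqref{eq:sigma} shows that $\sigma_i$ has at most a simple pole at $y$, with residue $(e-1)\tau$. Likewise $\sigma_j$ has residue $\tau$ there. Pairing $\sigma_l$ with regular $1$-forms on $Y_l$ and applying the residue theorem on $C_l$, we find
\[
\ev(t)=-(e-1)\ev^i_\tau-\ev^j_\tau=\ev^i_\tau-\ev^j_\tau .\qedhere
\]
\end{proof}

\begin{proposition}[Key vanishing]\label{prop:key}
We have $\Fil^m=\Fil^{m+1}$.
\end{proposition}

\begin{proof}
The elements $\ev^i_\tau-\ev^j_\tau$ of Lemma \ref{lem:match} generate a $k$-subspace of $V^\vee$ on which $\bar\theta$ vanishes. We show that it is all of $V^\vee$. Equivalently, we show that a tuple $(\lambda_i)\in V$ with $\lambda_i|_{Y_{ij}}=\lambda_j|_{Y_{ij}}$ for all $i,j$ is zero.

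We use the action of Chow correspondences on Hodge cohomology \cite[\S3]{CR11}. For a smooth projective curve $C$ and a smooth projective variety $T$ over $k$, a class in $\CH_1(C\times T)$ induces a map $H^0(T,\Omega_T^1)\to H^0(C,\Omega^1_C)$. This action is compatible with composition, graphs act by pull-back, and cycles supported over a point of $C$ act as zero. So it factors through $\CH_0(T_L)$, where $L=k(C)$.

The $\lambda_i$ thus define a homomorphism $\bigoplus_i\CH_0(Y_{i,L})\to H^0(C,\Omega_C^1)$. It kills each $\delta_{ij}(\alpha)$, so it factors through $\CH_0(Y_L)$. Now take $C\subset Y_i$. The generic point of $C$ maps to $\lambda_i|_C$, and a $k$-point maps to $0$. These two points have the same class by Proposition \ref{prop:special}. Hence $\lambda_i$ vanishes on every smooth projective curve in $Y_i$, so $\lambda_i=0$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

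\subsection{Exactness of the complex}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $R$ is complete, by Section \ref{sec:sss}. We may also assume that $L$ is finitely generated, since Chow groups commute with filtered unions of fields. The degree map is surjective because $Y$ has a $k$-point. By Proposition \ref{prop:special} its kernel is generated by the classes $\delta_{ij}(\alpha)$. These lie in the image of $\Phi$ by Proposition \ref{prop:double}.
\end{proof}

\begin{remark}
Suppose only that $X$ is geometrically connected and that an integer $N$ kills $\Azero(X_E)$ for the fields $E$ occurring in \HH{m+1}. The same proofs show that $N\cdot\Azero(Y_L)=0$ and that $N\delta_{ij}(\alpha)$ lies in the image of $\Phi$. So the homology of \eqref{eq:complex} is killed by $N^2$.
\end{remark}

\begin{remark}\label{rem:Enriques}
Condition \HH{0} suffices neither for Theorem \ref{thm:main} with $m=0$ nor for Theorem \ref{thm:CH0}. We recall a classical degeneration of Enriques surfaces over $R=\C[[t]]$.

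Let $\mathcal S\subset\proj^5_R$ be given by three equations $Q_l(x_0,x_1,x_2)+Q'_l(x_3,x_4,x_5)=0$. Choose them general, subject to the three conics $Q_l$ having a common point $q$ at $t=0$. Then $\mathcal S$ is regular and its special fibre has a node at $q$. The involution changing the signs of $x_3,x_4,x_5$ has $q$ as its only fixed point.

The quotient $\X$ of the blow-up of $\mathcal S$ at $q$ is strictly semi-stable. Its special fibre is $Y_0\cup Y_1$, where $Y_1\cong\proj^2$ is the branch divisor. The generic fibre is an Enriques surface and satisfies \HH{0} by \cite{BKL76}. Since $\OO(Y_1)$ is a square, the entry at $Y_1$ of every element in the image of $\Phi$ has even degree. So \eqref{eq:complex} is not exact for $L=\C$. By Construction \ref{const:rho}, sections through $Y_0$ and through $Y_1$ are not rationally equivalent.
\end{remark}

\subsection{Zero-cycles on the generic fibre}

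\begin{proof}[Proof of Theorem \ref{thm:CH0}]
The degree map is surjective by Hensel's lemma. Since $R$ is excellent and henselian, every $K$-scheme of finite type with a point over the completion $\widehat K$ has a $K$-point \cite{Gre66}. Spreading out a rational equivalence over a smooth $K$-variety and specializing shows that $\CH_0(X)\to\CH_0(X_{\widehat K})$ is injective. So we may assume that $R$ is complete. Replacing $\X$ by $\X\times\proj^2$, we may assume that $d\geq2$.

Let $N$ be as in \eqref{eq:exponent}, and let $x\in X(K)$. By Proposition \ref{prop:first} we have $[x]-[x_0]\in\Fil^1$. If $\charac k>0$, Proposition \ref{prop:key} shows that $\Fil^1=\Fil^n$ for all $n$.

Suppose that $\charac K=0$. Apply Lemma \ref{lem:deep}(a), with $n=1$ if $\charac k=0$ and with $n>2\mathrm v(N)$ otherwise. It gives $\Fil^1\subset N\cdot\Azero(X)=0$, so $[x]=[x_0]$.

Suppose that $\charac K=p$, and write $N=p^aN'$ with $p\nmid N'$. By Lemma \ref{lem:deep}(a) we have $\Fil^1\subset N'\cdot\Azero(X)$, so $p^a([x]-[x_0])=0$. If $X$ has a decomposition of the diagonal over a separable closure, then $\Azero(X_{K'})=0$ for some finite separable $K'/K$. Lemma \ref{lem:deep}(b) then gives $[x]=[x_0]$.

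For every finite extension $K''/K$, the variety $X_{K''}$ satisfies the same hypotheses with the same $N$, by Section \ref{sec:sss}. So these conclusions hold for all $K''$-points. Every closed point of $X$ is the push-forward of a point over its residue field, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A discrete valuation ring with fraction field of characteristic $0$ is excellent, and $X$ satisfies \HH{1} by Proposition \ref{prop:RC}. Apply Theorem \ref{thm:main} with $m=0$, and Theorem \ref{thm:CH0}(i).
\end{proof}

\begin{thebibliography}{KEW16}

\bibitem[BKL76]{BKL76} S. Bloch, A. Kas, D. Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compositio Math. \textbf{33} (1976), 135--145.

\bibitem[BS83]{BS83} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[BN23]{BN23} M. Bright, R. Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. \textbf{234} (2023), 819--891.

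\bibitem[CR11]{CR11} A. Chatzistamatiou, K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[CT83]{CT83} J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

\bibitem[EW16]{EW16} H. Esnault, O. Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 483--520.

\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GHS03]{GHS03} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GG05]{GG05} M. Green, P. Griffiths, \emph{On the tangent space to the space of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Stud. \textbf{157}, Princeton, 2005.

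\bibitem[Gre66]{Gre66} M. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

\bibitem[Har01]{Har01} U. Hartl, \emph{Semi-stability and base change}, Arch. Math. \textbf{77} (2001), 215--221.

\bibitem[HS25]{HS25} J. Hotchkiss, D. Stapleton, \emph{Complexes of stable birational invariants}, arXiv:2502.21090.

\bibitem[HW26]{HW26} W. Hu, P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem[KEW16]{KEW16} M. Kerz, H. Esnault, O. Wittenberg, \emph{A restriction isomorphism for cycles of relative dimension zero}, Camb. J. Math. \textbf{4} (2016), 163--196.

\bibitem[Kol04]{Kol04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. RIMS \textbf{40} (2004), 689--708.

\bibitem[Lan52]{Lan52} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[Lan24]{Lan24} J. Lange, \emph{On zero-cycles of varieties over Laurent fields}, arXiv:2402.14406.

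\bibitem[PS23]{PS23} N. Pavic, S. Schreieder, \emph{The diagonal of quartic fivefolds}, Algebr. Geom. \textbf{10} (2023), 754--778.

\bibitem[SS10]{SS10} S. Saito, K. Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. \textbf{172} (2010), 1593--1639.

\bibitem[Tia20]{Tia20} Z. Tian, \emph{Zero cycles on rationally connected varieties over Laurent fields}, arXiv:2010.04996.

\bibitem[TX26]{TX26} Z. Tian, Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Wu26]{Wu26} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\end{thebibliography}

\end{document}
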